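\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\epsilon}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\qq}{\mathsf{q}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Blow-up for 2D resistive MHD]{Finite time blow-up for the 2D inviscid resistive MHD equations in the critical Besov class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the 2D incompressible MHD equations with Laplacian magnetic diffusion and no viscosity. We construct a finite energy solution on the whole plane, without forcing, whose vorticity blows up in finite time. The initial magnetic field is smooth and compactly supported. Before the singular time the velocity is continuous with values in $B^1_{\infty,1}\subset C^1$, a class in which the system is locally well-posed and the 2D Euler equations are globally well-posed. The case of $C^{1,\alpha}$ or smooth initial velocity is left open.
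\end{abstract}

\maketitle

\section{Introduction}

It is a long-standing question whether a planar, inviscid and electrically resistive fluid can develop a singularity. The velocity $u$ and the magnetic field $b$ obey
\begin{equation}\label{MHD}
\begin{split}
&\partial_tu+u\cdot\nabla u+\nabla P=b\cdot\nabla b,\\
&\partial_tb+u\cdot\nabla b=b\cdot\nabla u+\Delta b,\qquad \dv u=\dv b=0,\qquad x\in\R^2 .
\end{split}
\end{equation}
The known estimates come very close to global regularity. Weak solutions exist globally in $H^1$ (Lei--Zhou \cite{LZ}, Cao--Wu \cite{CW}), and the vorticity $\omega=\curl u$ is bounded a priori in every Lebesgue space with finite exponent at least two (Jiu--Niu--Wu--Xu--Yu \cite{JNWXY}). Smooth solutions are global when the diffusion is of order larger than two (Cao--Wu--Yuan \cite{CWY}, Jiu--Zhao \cite{JZ}), and a logarithmic strengthening is already enough (Ag\'elas \cite{Ag}, Yuan--Zhao \cite{YZ}). For \eqref{MHD} itself there are global results for small data \cite{ZZ,WZ,YY}; see \cite{Ang} for a recent account of the large data problem.

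Let us explain where the difficulty lies. Near a point at which $b\approx\beta$, a small-scale velocity $V$ induces the field $-\Delta^{-1}(\beta\cdot\nabla V)$. The resulting Lorentz force is $-\cR V$, where
\[
\cR=(\beta\cdot\nabla)^2\Delta^{-1}.
\]
This operator damps the energy, but it is unbounded on $L^\infty$. For this reason such equations are ill-posed for merely bounded vorticity; see Elgindi--Masmoudi \cite{EM}, Wu--Zhao \cite{WuZ} and Elgindi--Shikh Khalil \cite{EK}. The obstruction disappears in the critical class $u\in B^1_{\infty,1}$, where \eqref{MHD} is locally well-posed (Ye--Yin \cite{YY}). When $b=0$, solutions in this class are global (Vishik \cite{V}, Hmidi--Keraani \cite{HK}).

In this paper we show that, for \eqref{MHD}, solutions in this class can blow up. To our knowledge, no singularity had been constructed for \eqref{MHD} on the plane in a class of local well-posedness. The construction rests on three observations, which we first describe informally.
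\begin{itemize}
\item Suppose that a strain of rate $S$ stretches the fluid by a factor $e^{E}$ and then undoes the stretching. We call the turning point a \emph{fold}. Near a fold, an exponentially weak shear flow rearranges the vorticity by an essentially arbitrary shear.
\item Two such rearrangements produce a pattern with a corner on about $E$ dyadic scales. On this pattern $\cR$ has size $E$, and it acts for a time $E/S$. Thus two folds multiply the amplitude of the vorticity by $E^2/S$.
\item Vorticity amplified in this way can generate a stronger strain with new folds on a later and shorter time interval.
\end{itemize}
With $S=E^{5/4}$, eight folds give a gain of $E^3$, while the next strain requires only $E^{9/4}$. So the process can be repeated infinitely often at a summable cost in the initial norm.

Several ingredients have predecessors. Nested pieces of vorticity whose velocity gradients add up at one point were used by Bourgain--Li \cite{BL}. Their one-way interaction, from large scales to small ones, is quantified by Kiselev--\v{S}ver\'ak \cite{KS} and Jeong--Yoneda \cite{JY}. Blow-up by a sequence of layers, each amplified by the preceding ones, is the strategy of C\'ordoba--Mart\'inez-Zoroa \cite{CM}. Exact shear waves on a linear flow go back to Kelvin; see Craik--Criminale \cite{CC}. The fact that tiny perturbations at a tangency act as arbitrary shears is familiar in smooth dynamics (Gonchenko--Turaev--Shilnikov \cite{GTS}).

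\section{The reduced equations and the main theorem}

We write $x\wedge y=x_1y_2-x_2y_1$, and $\angle(p,q)\in[0,\pi/2]$ is the angle between the lines spanned by $p$ and $q$. Matrices carry the operator norm. It is convenient to define the Fourier transform and the Wiener norm by
\[
f(x)=\int_{\R^2}\hat f(\zeta)e^{i\zeta\wedge x}\,d\zeta,\qquad \|f\|_{\W}=\|\hat f\|_{L^1}\le C\|f\|_{L^2}^{1/2}\|f\|_{H^2}^{1/2}.
\]
This norm is invariant under affine changes of variables. Let $\cY$ be the space of divergence-free $u\in H^1(\R^2)$ with $\|\nabla u\|_\W<\infty$. Then $\cY\subset B^1_{\infty,1}\subset C^1$.

\begin{theorem}[Finite time blow-up]\label{thm:main}
There are $u_0\in\cY$, a divergence-free $b_0\in C_c^\infty(\R^2)$, a time $T\in(0,\infty)$, and a solution $(u,b)\in C([0,T);\cY\times\cY)$ of \eqref{MHD} with data $(u_0,b_0)$, such that for some $c>0$
\[
\|\omega(t)\|_{L^\infty}\ge c\,(T-t)^{-4}\qquad\text{for all $t$ close to $T$.}
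\]
\end{theorem}

\begin{remark}
The solution is Lipschitz and has finite energy, so it is unique in its class by the $L^2$ estimate for differences. It is a limit of smooth solutions in $C([0,T-\delta];\cY\times\cY)$ for each $\delta>0$. The proof gives no H\"older modulus for $\nabla u_0$, and the theorem does not decide the regularity problem for smooth data.
\end{remark}

\subsection{Layers}
Fix $0\le t_0<T'\le1$ and a continuous $\beta:[0,T']\to\R^2$ with $|\beta-(1,-1)|<1/10$. A \emph{program} is a continuous trace-free matrix function $A$ on $[0,T']$. A nonzero solution of $\dot p=Ap$ is a \emph{material vector}. A \emph{layer} over $A$ is a divergence-free solution $V\in C([0,T'];H^\infty)$ of
\begin{equation}\label{layer}
\partial_tV+(Ax+V)\cdot\nabla V+AV+\nabla P=-\cR V .
\end{equation}
Its vorticity $w$ satisfies $\partial_tw+(Ax+V)\cdot\nabla w=-\cR w$. The \emph{output} and the \emph{cost} of the layer are
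\[
\cO(t)=\nabla V(t,Y(t))\quad\text{and}\quad \sup_{t\le t_0}\|w(t)\|_\W,\qquad\text{where } \dot Y=AY+V(t,Y),\quad Y(0)=0 .
\]
To \emph{add} the layer means to replace $A$ by $A+\cO$. We say that $\tilde A$ is \emph{reachable from $A$ at cost $\mathfrak c$} if it is a uniform limit of programs obtained by adding finitely many layers in succession, with total costs at most $\mathfrak c+o(1)$. Set
\[
N(p)x=\frac{x\wedge p}{|p|^2}\,p,\qquad r(t,p)=\frac{(\beta\wedge p)^2}{|p|^2}=\beta\wedge N(p)\beta .
\]
Then $N$ is the symbol of $w\mapsto\nabla V$, and $r$ is the symbol of $\cR$. In particular $\frac d{dt}\curl\cO=-\beta\wedge\cO\beta$, where $\curl A=a_{21}-a_{12}$. Hence
\begin{equation}\label{Xi}
\Xi[A](t):=\curl A(t)+\int_0^t\beta\wedge A\beta\qquad\text{satisfies}\qquad |\Xi[\tilde A]-\Xi[A]|\le\mathfrak c .
\end{equation}
If $p$ is a material vector and $\eta\in C_c^\infty(\R)$, then the \emph{shear}
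\begin{equation}\label{shear}
V=\frac{\gamma(t)}{|p|^2}\,\eta(p\wedge x)\,p,\qquad \dot\gamma=-r(t,p)\gamma,
\end{equation}
solves \eqref{layer}, with $\cR$ acting as multiplication by $r(t,p)$. Its vorticity is $-\gamma\eta'(p\wedge x)$. The next two lemmas are proved in the Appendix.

\begin{lemma}\label{lem:shadow}
Let $\bar V=V'+\sum V_i$, where $V'\in C([0,T'];H^\infty)$ is divergence-free and the $V_i$ are finitely many pairwise non-parallel shears. Suppose that $\bar V$ solves \eqref{layer} up to an error of size at most $\delta>0$ in $L^1_tH^4$, and that for some $\Gamma\ge1$
\[
\int_0^{T'}\big(|A|+\|\nabla\bar V\|_{L^\infty}\big)\,dt\le\Gamma,\qquad \|\bar V\|_{L^\infty_tW^{5,\infty}}\le e^\Gamma,\qquad\delta\le e^{-C\Gamma}.
\]
Then there is a layer $V$ with $|V-\bar V|+|\nabla V-\nabla\bar V|\le e^{C\Gamma}\delta$ on any prescribed compact set, and
\[
\|\curl V(t)\|_\W\le\|\curl V'(t)\|_\W+C\sum|\gamma_i(t)|\,\|\eta_i'\|_{H^1}+e^{C\Gamma}\delta .
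\]
Moreover, a layer persists under small uniform changes of $(A,\beta)$, with small changes of output and cost.
\end{lemma}

It follows that reachability is transitive, with additive costs. Taking $\eta(0)=0$ and $\eta'(0)=-1$ in \eqref{shear}, we also see that
\begin{equation}\label{wave}
A+\gamma N(p)\quad\text{is reachable from $A$ at cost } C\sup|\gamma| .
\end{equation}
For a solution $(u,b)\in C([0,T'];H^\infty)$ of \eqref{MHD}, let $X(t)$ be the fluid trajectory issued from the origin. We call $(\nabla u(t,X(t)),b(t,X(t)))$ the \emph{trace} of the solution.

\begin{lemma}\label{lem:glue}
Let $(u,b)$ have trace $(A,\beta)$, and let $\tilde A$ be reachable from $A$ at cost $\mathfrak c$. For every $\delta>0$ there is a solution $(\tilde u,\tilde b)\in C([0,T'];H^\infty)$ of \eqref{MHD} with $\tilde b(0)=b(0)$, whose trace is uniformly within $\delta$ of $(\tilde A,\beta)$, and such that
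\[
\sup_{t\le t_0}\|\curl(\tilde u-u)\|_\W\le\mathfrak c+\delta,\qquad \sup_{t\le T'}\big(\|\tilde u-u\|_{H^1}+\|\tilde b-b\|_{\cY}\big)\le\delta .
\]
\end{lemma}

\subsection{Aligned matrices}
Let $0<\kappa\le1/100$. We call a trace-free matrix $A$ with $\lambda:=a_{11}>0$ \emph{$\kappa$-aligned} if
\[
|a_{21}-\kappa^2a_{12}|\le2\kappa\lambda,\qquad |a_{12}-\kappa^2a_{21}|\le2\kappa\lambda .
\]
These inequalities say that the cone $|p_2|\le\kappa|p_1|$ is forward invariant and the cone $|p_1|\le\kappa|p_2|$ is backward invariant. The $\kappa$-aligned matrices form a convex cone. A perturbation of size $\delta\lambda$, with $\delta$ small, increases $\kappa$ by at most $C\delta$.

If a program is $\kappa$-aligned on an interval, we denote by $p_+$ the material vector equal to $e_1$ at the left endpoint, and by $p_-$ the one equal to $e_2$ at the right endpoint. They stay in the two cones, and $\frac d{dt}\log|p_\pm|$ differs from $\pm\lambda$ by at most $7\kappa^2\lambda$.

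\begin{lemma}\label{lem:pair}
On such an interval let $p=sp_++p_-$ and $q=sp_+-p_-$ with $s>0$, and put $x=s|p_+|/|p_-|$. Then $N(p)-N(q)$ is $\kappa$-aligned, and its first diagonal entry equals $\sech(\log x)$ up to a factor in $[0.99,1.01]$. Also $r(t,p)-r(t,q)\asymp\angle(p,q)\asymp\sech(\log x)$.
\end{lemma}

\begin{proof}
If $p$ and $q$ have polar angles $\vartheta$ and $\vartheta'$, then $N(p)-N(q)=\sin(\vartheta-\vartheta')\Sigma$, where $\Sigma$ is the reflection in the line of angle $(\vartheta+\vartheta')/2$. Let $\varphi_+$ and $\pi/2+\varphi_-$ be the polar angles of $p_+$ and $p_-$, so that $|\tan\varphi_\pm|\le\kappa$. As complex numbers, $pq=|p_-|^2(x^2e^{2i\varphi_+}+e^{2i\varphi_-})$. Thus $(\vartheta+\vartheta')/2$ lies between $\varphi_+$ and $\varphi_-$, which means that $\Sigma$ is $\kappa$-aligned. Finally
\[
\sin(\vartheta-\vartheta')=\frac{2x\cos(\varphi_+-\varphi_-)}{|x^2e^{2i\varphi_+}+e^{2i\varphi_-}|}\qquad\text{and}\qquad 1\le\beta\wedge\Sigma\beta\le3 .\qedhere
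\]
\end{proof}

If $p$ and $\tilde p$ are material vectors of $A$ and $\tilde A$ respectively, then
\begin{equation}\label{wr}
\frac d{dt}(p\wedge\tilde p)=\tilde p\wedge(\tilde A-A)p,\qquad \Big|\frac d{dt}\log\frac{|\tilde p|}{|p|}\Big|\le C|A|\,\angle(p,\tilde p)+|\tilde A-A| .
\end{equation}
A continuity argument gives the following consequence.

\begin{lemma}\label{lem:stab}
Suppose that $|p(t')|\ge\rho|p(t)|$ for all $t\le t'$ in an interval. Let $\alpha$ be the sum of $\int|\tilde A-A|$ and the initial value of $\angle(p,\tilde p)$. If $\alpha\rho^{-2}(1+\int|A|)$ is small, then $\angle(p,\tilde p)\le C\alpha\rho^{-2}$ throughout, and $|\tilde p|/|p|$ varies by at most a factor $2$.
\end{lemma}

\subsection{The inductive step}
For a large parameter $E$ we put
\[
S=E^{5/4},\qquad L=10^{-8}E,\qquad \eps=e^{-5E/4},\qquad K=10^{60},\qquad\bar\kappa=10^{-3}.
\]
Two more absolute constants, $\kappa_*$ and $C_1$, will be fixed in Section \ref{sec:folds}. The constants $c$, $C$ and those implicit in $\asymp$ never depend on $E$.

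\begin{definition}
A program is \emph{$(E,\kappa)$-admissible} if there are times $t_0<s_0<t_1<\dots<s_9<t_{10}<s_{10}=T_*<T'$ with the following properties.
\begin{enumerate}
\item[(A1)] $|A|\le C_1S$ on $[0,T']$, and $\int_0^{t_0}|A|\le E/10$.
\item[(A2)] On each \emph{leg} $[t_i,s_i]$ the program is $\bar\kappa$-aligned with $\lambda\ge S/C_1$. The integral of $\lambda$ over the leg is within $E/1000$ of $2E$ if $i\le9$, and within $E/1000$ of $E$ if $i=10$.
\item[(A3)] Each \emph{fold} $[s_{i-1},t_i]$, $1\le i\le10$, has length at most $C_1/S$. Its \emph{defect} $d_i:=\angle(p_+^{i-1}(t_i),p_-^i(t_i))$ is at most $E^{-5}$. Here $p^i_\pm$ are the vectors $p_\pm$ of leg $i$, continued as material vectors.
\item[(A4)] The \emph{tail} $[T_*,T']$ has length $L/(1000S)$, and there the program is $\kappa$-aligned with $S\le\lambda\le30S$.
\end{enumerate}
\end{definition}

\begin{prop}\label{prop:step}
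The following holds for all sufficiently large $E$.
\begin{enumerate}
\item[(a)] Let $A$ be $(E,\kappa)$-admissible with $\kappa\le\kappa_*/2$. Then there is a program $\tilde A$, reachable at cost $E^{-1/2}$, with $|\tilde A-A|\le E^{-2}$ on $[0,T_*]$, such that every program close enough to $\tilde A$ is $(KE,\kappa+E^{-1/5})$-admissible on some $[0,\tilde T']\subset[0,T']$, with $\tilde t_0=T_*$.
\item[(b)] Let $|A|\le1$ and $T'=L/(1000S)$. Then there is a program $\tilde A$, reachable at finite cost, such that every program close enough to $\tilde A$ is $(KE,\kappa_*/4)$-admissible on some $[0,\tilde T']$, with $\tilde t_0=0$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main} from Proposition \ref{prop:step}]
Take $b_0\in C_c^\infty$ with $b_0(0)=(1,-1)$, and the local smooth solution with data $(0,b_0)$. For $E_0$ large, part (b) applies to its trace. Put $E_n=K^nE_0$. We apply (b) once and (a) repeatedly, each time followed by Lemma \ref{lem:glue} with a very small $\delta$. This is possible because $\sum E_n^{-1/5}\le\kappa_*/4$.

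We obtain smooth solutions $(u^n,b^n)$, $n\ge1$, on decreasing intervals $[0,T_n']$, whose traces $(A^n,\beta^n)$ are admissible at level $E_n$. Let $T_n$ be the time $t_0$ of level $n$. Then $0=T_1<T_2<\cdots$ increases to some $T\le\inf T'_n$, and the legs and folds of level $n$ fill $[T_n,T_{n+1}]$. Also
\[
\sup_{t\le T_n}\big(\|u^{n+1}-u^n\|_\cY+\|b^{n+1}-b^n\|_\cY\big)\le CE_n^{-1/2}.
\]
Hence $(u^n,b^n)$ converges to a solution $(u,b)\in C([0,T);\cY\times\cY)$ with $b(0)=b_0$.

Let $t\in[T_n,T_{n+1}]$ with $n\ge2$. Then $\|\omega(t)\|_{L^\infty}\ge|\curl A^{n+1}(t)|-C$. By \eqref{Xi}, $\Xi[A^{n+1}]$ is bounded uniformly in $n$. For $m\le n$ we have $|A^{n+1}-A^m|\le1$ on $[T_m,T_{m+1}]$. On a leg $\beta\wedge A^m\beta\ge\lambda$, and each fold contributes $O(1)$ to the integral in \eqref{Xi}. Therefore
\[
\|\omega(t)\|_{L^\infty}\ge E_{n-1}-Cn .
\]
Since $T-t\ge T_{n+2}-T_{n+1}\ge cE_n^{-1/4}$ by (A1) and (A2), the theorem follows.
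\end{proof}

\section{Amplification along a folded flow}\label{sec:amp}

In this section and the next we start from an admissible program and modify it many times. The total change on $[0,T_*]$ will be at most $E^{-2}$. So (A1) and (A2) persist there with slightly worse constants, and this is all that we use.

\subsection{Closing the folds}
Let $F$ solve $\dot F=AF$ with $F(T_*)=I$. Let $\zeta_i$ and $\zeta_i^-$ be unit vectors with $F\zeta_i\parallel p_+^i$ and $F\zeta_i^-\parallel p_-^i$. Thus $\zeta_{10}^-=e_2$ and $\angle(\zeta_{10},e_1)\le2\bar\kappa$. Let $\zeta_i^*$ be the unit vector of polar angle $(i+1)\pi/40$. We call $A$ \emph{$\delta$-closed} if $\angle(\zeta_i,\zeta_i^*)\le\delta$ for $0\le i\le9$. For $\delta\le1/100$ the lines of $\zeta_0,\dots,\zeta_{10},e_2$ are then uniformly transversal. Define $h_i$ by $|F(t_i)\zeta_i|=e^{-h_i}$, and put $h_{11}=0$.

\begin{lemma}\label{lem:geom}
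Let $A$ be $\frac1{100}$-closed. On leg $i$ the function $\Lambda=\log|F\zeta_i|$ increases from $-h_i$ to $h_{i+1}+O(1)$, and
\begin{equation}\label{geom}
|F(t)\zeta|\asymp e^{\Lambda(t)}|\zeta\wedge\zeta_i^-|+e^{-\Lambda(t)}|\zeta\wedge\zeta_i| .
\end{equation}
Moreover $|h_i-E|\le E/50$ for $0\le i\le10$, and $\angle(\zeta_{i-1}^-,\zeta_i)+d_i\le Ce^{-2h_i}$ for $1\le i\le10$.
\end{lemma}

\begin{proof}
We argue by descending induction. Suppose that $\zeta_i$ and $\zeta_i^-$ are uniformly transversal, as they are for $i=10$. Their images under $F$ are almost orthogonal on leg $i$, and $\det F=1$. This gives \eqref{geom}.

Hence $|F\zeta|\asymp e^{-h_i}+e^{h_i}|\zeta\wedge\zeta_i|$ for unit $\zeta$ throughout fold $i$. In particular $|F\zeta_{i-1}|\asymp|F\zeta_i^-|\asymp e^{h_i}$ there, so $d_i\le Ce^{-2h_i}$. At time $s_{i-1}$ the vector $F\zeta_{i-1}^-$ is almost orthogonal to $F\zeta_{i-1}$, so its length is at most $Ce^{-h_i}$. Thus $\angle(\zeta^-_{i-1},\zeta_i)\le Ce^{-2h_i}$, and $\zeta_{i-1}^-$ is transversal to $\zeta_{i-1}$. Finally, by (A2), $h_{10}$ is within $E/700$ of $E$, and $h_{i-1}+h_i$ is within $E/700$ of $2E$.
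\end{proof}

\begin{lemma}\label{lem:close}
If $d=\max d_i\le E^{-4}$, then a $\frac1{200}$-closed program $\tilde A$ is reachable, with both the cost and $\sup|\tilde A-A|$ at most $CS(d+e^{-1.9E})$.
\end{lemma}

\begin{proof}
We put $\zeta_{i-1}$ in position for $i=10,9,\dots,1$ in turn. At stage $i$, the proof of Lemma \ref{lem:geom} applies to the legs $i,\dots,10$. Write $\zeta_{i-1}\parallel\zeta_{i-1}^*+s\zeta_i$. By \eqref{geom} at time $t_i$, we have $|s|\le C(1+d_ie^{2h_i})$.

Add $\gamma N(F\zeta_i)$ as in \eqref{wave}. The new fundamental matrix is exactly $FG$, where
\[
G(t)y=y-g(t)(y\wedge\zeta_i)\zeta_i,\qquad g(t)=\int_t^{T_*}\frac{\gamma}{|F\zeta_i|^2}\,dt'.
\]
Each $\zeta_j$ is replaced by the direction of $G(t_j)^{-1}\zeta_j$. Since $|g(t_{i-1})|\ge c\,e^{2h_i}S^{-1}\sup|\gamma|$, we can cancel $s$ with $\sup|\gamma|\le CS(d_i+e^{-2h_i})$. The vector $\zeta_i$ does not move. For $j>i$, $\zeta_j$ moves by $O(\sup|\gamma|)$, because $|F\zeta_i|\ge c$ on $[t_{i+1},T_*]$. By \eqref{wr} and the exponential growth on the legs, the remaining defects change by at most $C\sup|\gamma|/S$. So the bound survives the ten stages.
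\end{proof}

\subsection{A layer with ten shears}
We work in the material variable $y=F(t)^{-1}x$, in which $\cR$ has the symbol $r(t,F\zeta)$. Fix a nonzero function $\phi$ whose Fourier transform is smooth, even, nonnegative and supported within $1/10$ of $\pm e_2$. Let $B=e^{41L}$, and let $\eta_1,\dots,\eta_{10}$ satisfy
\begin{equation}\label{eta}
\operatorname{supp}\eta_i\subset\{B^{-1}\le|z|\le2\},\qquad |\eta_i^{(j)}|\le C_jB^{j+1}\quad(j\ge0).
\end{equation}
Put $\cT_i^\eta\theta(y)=\theta(y-\eta(\zeta_i\wedge y)\zeta_i)$. The \emph{ideal evolution} $\Theta$ starts from $\Theta(0)=\phi$ and obeys $\partial_t\Theta=-\cR\Theta$, except that at each time $t_i$, $1\le i\le10$, it is replaced by $\cT_i^{\eta_i}\Theta$. We write
\[
\cO[\theta](t)=\int\hat\theta(t,\zeta)N(F(t)\zeta)\,d\zeta .
\]

\begin{lemma}\label{lem:layer}
Let $A$ be $\frac1{100}$-closed with $|A|\le CS$, and suppose that $|F\zeta_i|>e^{-E/2}$ on the tail for $1\le i\le10$. Let $e^{-1.55E}\le|a|\le e^{-1.5E}$. Then $\|\Theta\|_\W\le e^{E/1000}$, and there is a layer of cost at most $C|a|$ whose output satisfies
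\[
|\cO-a\,\cO[\Theta]|\le|a|e^{-E/20},\qquad |F^{-1}\cO F|\le|a|e^{E/10}\qquad\text{on }[0,T'].
\]
\end{lemma}

\begin{proof}
Note that $\int_0^{T'}|A|\le CE$, so $|F|\le e^{CE}$.

\medskip
\textit{Step I: the shears.}
Let $D_i\ni t_i$ be the smallest interval containing $\{t:|F\zeta_i|\le e^{-E/2}\}$. By Lemma \ref{lem:geom}, (A1) and the hypothesis, $D_i\subset(t_{i-1},s_i)$, and $|F\zeta_i|\le Ce^{-E/2}$ on $D_i$. The $D_i$ are disjoint because $\det F=1$.

Take the shear \eqref{shear} with $p=F\zeta_i$ and profile $\eta_i$, and normalize $\gamma_i$ so that $\sigma_i:=\gamma_i/|F\zeta_i|^2$ has integral one over $D_i$. Since $\int_{D_i}|F\zeta_i|^{-2}\ge ce^{2h_i}/S$, we get
\[
0<\gamma_i\le e^{-1.9E},\qquad \sigma_i\le e^{-0.9E}\ \text{ outside }D_i .
\]
In the material variable, the total velocity and vorticity of the shears are $U=\sum\sigma_i\eta_i(\zeta_i\wedge y)\zeta_i$ and $w_{\rm sh}=-\sum\gamma_i\eta_i'(\zeta_i\wedge y)$. A vorticity $\theta$ generates the velocity $v[\theta]=\nabla^\perp\psi$, where $\nabla\psi=\frac1{2\pi}\nabla\log|Fy|*\theta$. The layer equation for $w=w_{\rm sh}+a\theta$ is
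\begin{equation}\label{theta}
(\partial_t+U\cdot\nabla+\cR)\theta=Q(\theta):=-a\,v[\theta]\cdot\nabla\theta-v[\theta]\cdot\nabla w_{\rm sh}-a^{-1}U\cdot\nabla w_{\rm sh} .
\end{equation}

\medskip
\textit{Step II: linear estimates.}
Let $\delta_i=B^{-2i-2}$, so that $\delta_{10}^{-10}\le e^{E/10^4}$. For $t\in D_i$ let $\|\theta\|_{k,\pp,t}$ be the $W^{k,\pp}$ norm formed with the derivatives $\delta_{i-1}\zeta_i\cdot\nabla$ and $\delta_i\zeta_i^\perp\cdot\nabla$. At other times use $\delta_i\nabla$, where $i$ is the number of intervals $D_j$ already passed. At each change of definition the new norm is at most $C_k$ times the old one.

The operator $\cR$ commutes with derivatives. It is bounded on $L^\pp$, $1<\pp<\infty$, uniformly in $F$, by a change of variables. On $D_i$ the commutators with the $i$-th shear have coefficients $\sigma_i\delta_i^j\delta_{i-1}^{-1}\eta_i^{(j)}=O(\sigma_i)$, $j\ge1$. All other commutators have coefficients $O(e^{-0.8E})$. Therefore
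\begin{equation}\label{lin}
\sup_t\|\theta\|_{k,\pp,t}\le C_{k,\pp}\Big(\|\theta(0)\|_{k,\pp,0}+\int_0^{T'}\|(\partial_t+U\cdot\nabla+\cR)\theta\|_{k,\pp,t}\,dt\Big).
\end{equation}
In the same way $\sup_t\|\Theta\|_{k,\pp,t}\le C_{k,\pp}$.

Next, let $\zeta$ be a unit vector and $\Pi$ a line parallel to $\zeta$. Define $\qq$ by $\qq'=3\pp'$, where primes denote conjugate exponents. We claim that
\begin{equation}\label{kernel}
\|\zeta\cdot\nabla\psi\|_{L^\pp(\Pi)}\le C_\pp|F|^{2/\pp'}\big(\|\theta\|_{L^\pp}+\|\theta\|_{L^\qq}\big).
\end{equation}
Indeed, on the line $y=s\zeta+d\zeta^\perp$, the function $\partial_s\log|Fy|$ is a translate of $s/(s^2+h^2)$ with $h=|d|/|F\zeta|^2$. Convolution with it is bounded on $L^\pp(\R)$ uniformly in $h$. By Young's inequality it also maps $L^\qq(\R)$ to $L^\pp(\R)$ with norm $Ch^{-2/\qq'}$. We use the first bound for $|d|\le1$ and the second for $|d|>1$, and then apply H\"older's inequality in $d$. This proves \eqref{kernel}.

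\medskip
\textit{Step III: the nonlinear solution.}
Fix $\pp_0\in(1,4/3)$ such that $|F|^{2/\pp_0'}\le e^{E/20}$. We write $\theta=\mathbf O(\mu)$ if $\sup_t\|\theta\|_{k,\pp,t}\le C_{k,\pp}\mu$ for all $k$ and all $1<\pp\le\pp_0$. Let $\theta=\mathbf O(\mu)$ and $\theta'=\mathbf O(\mu')$. By \eqref{kernel} and the Sobolev inequality on lines, the scaled derivatives of $v[\theta]$ of order $k$ are bounded by $C_ke^{E/20}\delta_{10}^{-1}\mu$. The term $v[\theta]\cdot\nabla w_{\rm sh}$ involves only $\zeta_i\cdot\nabla\psi$ on the strips $|\zeta_i\wedge y|\le2$, where \eqref{kernel} applies directly. Hence
\[
a\,v[\theta]\cdot\nabla\theta'=\mathbf O(e^{-E}\mu\mu'),\qquad v[\theta]\cdot\nabla w_{\rm sh}=\mathbf O(e^{-E}\mu).
\]
The last term of $Q$ is supported in a fixed ball, since distinct strips are transversal. The time integrals of its norms are at most $C_{k,\pp}e^{-E/4}$.

Let $\theta^0$ solve \eqref{theta} with right side $0$, and let $\theta^{j+1}$ solve it with right side $Q(\theta^j)$, all with datum $\phi$. By \eqref{lin}, $\theta^0=\mathbf O(1)$ and $\theta^{j}-\theta^{j-1}=\mathbf O(e^{-jE/4})$ for each fixed $j$. The terms $U\cdot\nabla\theta^j$ and $Q(\theta^j)$ are divergences of $H^\infty$ fields. (For $v[\theta]w_{\rm sh}$, use $|v[\theta]|\le|F|^2|y|^{-1}*|\theta|$, Young's inequality on lines, and $\pp_0<4/3$.) So each $\theta^j$ has finite energy.

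In the physical variable, $w_{\rm sh}+a\theta^j$ is thus the vorticity of an approximate solution as in Lemma \ref{lem:shadow}, with $\Gamma=CE$ and $\delta\le C_je^{CE-jE/4}$. Here $C$ does not depend on $j$. We fix $j$ so large that the error $e^{C\Gamma}\delta$ in that lemma, even when multiplied by $\sup|F|^2$, is below $e^{-2E}$.

For the resulting layer, $y(t)=F^{-1}Y$ satisfies $\dot y=U+a\,v[\theta^j]+O(e^{-2E})$. Since $U$ vanishes on $|y|\le B^{-1}$, we get $|y|\le e^{-E}$, and the shears do not contribute to the output. Thus
\[
|F^{-1}\cO F|\le|a|\,\|\nabla v[\theta^j]\|_{L^\infty}+e^{-2E}\le|a|e^{E/10},\qquad |\cO-a\,\cO[\theta^0]|\le|a|e^{-E/5}.
\]

\medskip
\textit{Step IV: comparison with the ideal evolution.}
Both $\theta^0$ and $\Theta$ are bounded by $e^{E/2000}$ in $H^2\cap W^{1,4/3}$. Outside $D_i$, the $i$-th shear changes $\theta^0$ by at most $e^{-E/2}$ in $L^2$.

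On $D_i$ we have $\angle(F\zeta,F\zeta_i^\perp)\le Ce^{-E/2}$ whenever $\angle(\zeta,\zeta_i)\ge e^{-E/2}$. Put $\bar r=r(t,F\zeta_i^\perp)$. By the H\"older and Hausdorff--Young inequalities on the remaining thin sector,
\begin{equation}\label{deep}
\|(\cR-\bar r)\theta\|_{L^2}\le Ce^{-E/8}\|\theta\|_{W^{1,4/3}},\qquad \big|\cO[\theta]-\theta|_{y=0}\,N(F\zeta_i^\perp)\big|\le Ce^{-E/4}\|\theta\|_{H^2}.
\end{equation}
So on $D_i$, up to errors $Ce^{-E/8+E/1000}$ in $L^2$, each of the two functions evolves by the scalar factor $\exp(-\int\bar r)$ and a shear $\cT_i^{s\eta_i}$. For $\theta^0$ we have $s=\int\sigma_i$, and for $\Theta$ we have $s=1_{t\ge t_i}$. These shears agree at the end of $D_i$, and both fix the origin.

By interpolation, $\|\theta^0-\Theta\|_\W\le e^{-E/17}$ outside $\bigcup D_i$, and the values at $y=0$ differ by at most $e^{-E/17}$ at all times. With \eqref{deep} this proves the estimate of the output. The cost is at most $C|a|$, because $\|\Theta\|_\W\le\|\phi\|_\W$ for $t\le t_0$ and $\gamma_i\|\eta_i'\|_{H^1}\ll|a|$.
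\end{proof}

\subsection{Averaging over the shears}
For a material vector $p$, put $\gamma_p(t)=\exp(-\int_{T_*}^tr(t',p)\,dt')$. We say that $\tilde A$ results from $A$ by a \emph{move} with the pair $(p,q)$ if
\begin{equation}\label{move}
|\tilde A-A-\eps\mathcal P|\le\eps e^{-\sqrt E}\ \text{ on }[0,T'],\qquad \mathcal P=1_{t\ge T_*}\big(\gamma_pN(p)-\gamma_qN(q)\big).
\end{equation}
Two shears of this strength would cost $C\eps$. The main point of the paper is that the folds make a move much cheaper.

\begin{prop}\label{prop:amp}
Let $A$ be $\frac1{200}$-closed with $|A|\le CS$. Assume the following for all $T_*\le t\le t'\le T'$.
\begin{enumerate}
\item[(i)] Every material vector $\bar p$ with $\angle(\bar p(T_*),e_2)\ge1/10$ satisfies $|\bar p(t')|\ge E^{-100}|\bar p(t)|$.
\item[(ii)] $|p(t')|\ge e^{-L/4}|p(t)|$, and likewise for $q$. At time $T_*$, both $p$ and $q$ make an angle at most $1/10$ with $e_2$, and $\angle(p,q)\le e^{-2\sqrt E}$.
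\end{enumerate}
Then a $\frac1{200}$-closed program satisfying \eqref{move} is reachable at cost $C\eps E^{-3}$.
\end{prop}

\begin{proof}
In Steps I--III we work over any $\frac1{100}$-closed program that is uniformly within $e^{-E}$ of $A$. The objects $F$ and $\zeta_i$ refer to that program. By (i) and Lemma \ref{lem:stab}, Lemma \ref{lem:layer} applies to it.

\medskip
\textit{Step I: multiplication as an average of shears.}
Let $h$ be smooth, odd and nondecreasing, with $h=0$ on $[0,1/2]$ and $h=1$ on $[1,\infty)$. Put $\chi_0=1-|h|$ and $\chi(z)=\chi_0(z)-\chi_0(e^{40L}z)$. Let $\mu=e^{36L}$, and choose $\mu',\mu''$ so that
\[
\mu\zeta_9+\mu'\zeta_{10}\parallel p(T_*),\qquad\mu\zeta_9+\mu''\zeta_{10}\parallel q(T_*).
\]
Then $|\mu'|\asymp\mu$ and $|\mu'-\mu''|\le C\mu e^{-2\sqrt E}$. Define
\begin{gather*}
f_i(z)=h(e^{(4i+1)L}z)-h(e^{4iL}z)\qquad(1\le i\le8),\\
f_9(z)=\chi(z)\sin\mu z,\qquad f_{10}(z)=\tfrac12\chi(z)(\sin\mu'z-\sin\mu''z).
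\end{gather*}
All of them satisfy $|f_i|\le1$. The function $\Psi(z)=\chi_0(z/2)-\chi_0(2e^{40L}z)$ equals one on their supports. Let $H=\max(h,0)$.

For each $i$ choose, independently and uniformly, $\varsigma_i\in\{\pm1\}$, $\xi_i\in[-2,2]$ and $b_i\in[0,e^L]$. Set
\[
\eta_i=b_i\Psi\,H(\xi_i-f_i)\ \text{ if }\varsigma_i=1,\qquad \eta_i=b_i\Psi\,H(\xi_i)\ \text{ if }\varsigma_i=-1 .
\]
These profiles satisfy \eqref{eta}. For any continuous $g$ and any $|f|\le1$, a translation in $\xi$ gives
\[
\int_{-2}^2\big[g(H(\xi-f))-g(H(\xi))\big]\,d\xi=f\,(g(0)-g(1)).
\]
Consequently
\begin{equation}\label{avg}
\mathbb E\big[\varsigma_i\cT_i^{\eta_i}\big]=\tfrac18\,f_i(\zeta_i\wedge y)\,(1-\mathcal K_i),
\end{equation}
where $\mathcal K_i$ is the average of the translations by $b_i\zeta_i$. Its symbol is bounded by $\min(1,2e^{-L}/|\zeta\wedge\zeta_i|)$. Let $\varsigma=\varsigma_1\cdots\varsigma_{10}$ and $\bar\Theta=8^{10}\,\mathbb E[\varsigma\Theta]$. Then $\bar\Theta=0$ for $t<t_{10}$.

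\medskip
\textit{Step II: the gain.}
Let $m_i(\zeta)=\exp(-\int_{t_i}^{t_{i+1}}r(t,F\zeta)\,dt)$ for $1\le i\le9$, and let $m_0$ be the same expression on $[0,t_1]$. Write $f_i(z)=\int\hat f_i(\mu_i)e^{i\mu_iz}d\mu_i$ and $\zeta^i=\zeta^0+\sum_{j\le i}\mu_j\zeta_j$. By \eqref{avg}, the Fourier transform of $\bar\Theta(t_{10})$ is the image under $\zeta^{10}$ of the measure
\begin{equation}\label{measure}
\hat\phi(\zeta^0)\prod_{i=1}^{10}m_{i-1}(\zeta^{i-1})\big(1-\mathcal K_i(\zeta^{i-1})\big)\hat f_i(\mu_i)\ d\zeta^0\,d\mu_1\cdots d\mu_{10}.
\end{equation}
For $i\le8$ we have
\[
\hat f_i(\mu_i)=\frac{\varpi(e^{-(4i+1)L}\mu_i)-\varpi(e^{-4iL}\mu_i)}{\pi\sqrt{-1}\,\mu_i},
\]
where $\varpi$ is a real even Schwartz function with $\varpi(0)=1$. So $\hat f_i$ is odd, and it differs by $O(1)$ in $L^1$ from the restriction of $(\pi\sqrt{-1}\mu_i)^{-1}$ to $4iL\le\log|\mu_i|\le(4i+1)L$. The total variation of \eqref{measure} is $O(L^8)$.

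At the price of $O(L^8e^{-L})$ in total variation, we make the following simplifications. We restrict to $(4i-1)L\le\log|\mu_i|\le(4i+2)L$ for $i\le8$. We replace $\chi$ by $\chi_0$. We restrict $\mu_9$ and $\mu_{10}$ to distance $e^L$ from the frequencies of the respective sines. We then drop the $\mathcal K_i$, since $|\zeta^{i-1}\wedge\zeta_i|\ge c$ on the remaining set.

For $1\le i\le9$ and $e^{-8L}\le|s|\le1$, let $M_i(s)=m_i(\zeta_i+s\zeta_i^-)$. Then $M_i\asymp1$, and $|sM_i'(s)|\le C$ by \eqref{geom}. The vectors $F(\zeta_i\pm s\zeta_i^-)$ form a pair as in Lemma \ref{lem:pair}. Along leg $i$, $\log x$ increases at a rate $\asymp S$ from below $-E$ to above $E$. On the following fold the two directions are exponentially close. Hence
\begin{equation}\label{odd}
M_i(s)-M_i(-s)\ \text{ has a fixed sign and size }\asymp S^{-1}\qquad\text{for } e^{-8L}\le s\le1 .
\end{equation}
Consecutive frequencies differ by a factor at least $e^L$. So on the remaining set $m_i(\zeta^i)=M_i(\mathsf s_i)+O(e^{-L})$, where
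\[
\mathsf s_1=c_1\frac{\zeta_1\wedge\zeta^0}{\mu_1},\qquad \mathsf s_i=c_i\frac{\mu_{i-1}}{\mu_i}\quad(2\le i\le9),\qquad|c_i|\asymp1,
\]
and in $\mathsf s_9$ we may replace $\mu_9$ by $\pm\mu$. The integral over $\zeta^0,\mu_1,\dots,\mu_8$ becomes
\[
\mathcal G=\int\hat\phi\,m_0\prod_{i=1}^8\hat f_i(\mu_i)\prod_{i=1}^9M_i(\mathsf s_i).
\]
We sum over the sign changes of these nine variables. They correspond bijectively to the sign changes of $\mathsf s_1,\dots,\mathsf s_9$. The factor $\hat\phi\,m_0$ is even, and $\prod_{i\le8}\hat f_i$ changes sign exactly as $\mathsf s_2\mathsf s_4\mathsf s_6\mathsf s_8$ does. Thus we may integrate over $\mu_1,\dots,\mu_8>0$ and $\zeta^0$ near $e_2$, with $\prod M_i$ replaced by
\[
\prod_{i\text{ odd}}\big(M_i(\mathsf s_i)+M_i(-\mathsf s_i)\big)\prod_{i\text{ even}}\big(M_i(\mathsf s_i)-M_i(-\mathsf s_i)\big).
\]
By \eqref{odd}, this product has a fixed sign and size $\asymp S^{-4}$. It does not depend on the sign of $\mu_9$. We conclude that $\mathcal G$ is real and
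\[
|\mathcal G|\asymp L^8S^{-4}\asymp E^3 .
\]

\medskip
\textit{Step III: the mean output.}
For $t\ge t_{10}$, $\cO[\bar\Theta]$ is the integral of $\mathcal N_t(\zeta^{10})$ against \eqref{measure}, where
\[
\mathcal N_t(\zeta)=\exp\Big(-\int_{t_{10}}^tr(t',F\zeta)\,dt'\Big)N(F(t)\zeta).
\]
The line of $\zeta^{10}$ is within $Ce^{-2L}$ of the line of one of the vectors $\zeta'_\pm=\mu\zeta_9\pm\mu'\zeta_{10}$ and $\zeta''_\pm=\mu\zeta_9\pm\mu''\zeta_{10}$. These lines are transversal to $\zeta_{10}$. So for $t\le T_*$, by \eqref{geom}, $\mathcal N_t$ is uniformly Lipschitz in the angle near them. For $t\ge T_*$ we use Lemma \ref{lem:stab}, with (ii) for $\zeta_+',\zeta_+''$, and with (i) for $\zeta'_-,\zeta''_-$, whose lines are close to that of $(2,1)$. We get
\[
\cO[\bar\Theta]=\tfrac14\mathcal G\big(\mathcal N_t(\zeta_-')-\mathcal N_t(\zeta_-'')-\mathcal N_t(\zeta'_+)+\mathcal N_t(\zeta_+'')\big)+O(L^8e^{-L}).
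\]
For the same reasons, the first two terms in the bracket cancel up to $E^Ce^{-2\sqrt E}$ at all times, and the last two do so for $t\le T_*$. Hence there is a number $\mathcal G'$ with $|\mathcal G'|\asymp E^3$ such that
\begin{equation}\label{mean}
\mathbb E\big[\varsigma\,\cO[\Theta]\big]=\mathcal G'\mathcal P+O(E^Ce^{-2\sqrt E})\qquad\text{on }[0,T'].
\end{equation}

\medskip
\textit{Step IV: many layers.}
We add $n=\lceil e^{E/4}\rceil$ layers from Lemma \ref{lem:layer} in succession. Each has fresh random profiles and the amplitude $a=\varsigma\eps/(n\mathcal G')$, where $\mathcal G'$ is computed for the current program. The total cost is at most $C\eps E^{-3}$.

Each layer changes the program by at most $|a|e^{E/100}$. It replaces $F$ by $FG$, where $\dot G=F^{-1}\cO FG$ and $G(T_*)=I$, so $|G-I|\le2|a|e^{E/10}$. Thus all intermediate programs are $\frac1{100}$-closed and within $e^{-E}$ of $A$, as required above.

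On each of the eleven intervals cut out by $t_1,\dots,t_{10}$, the function $\cO[\Theta]$ and its time derivative are bounded by $e^{E/100}$. We use the orthogonality of martingale differences in the direct sum of the spaces $H^1$ of these intervals. It gives a realization for which $\sum a\,\cO[\Theta]$ is uniformly within $\eps n^{-1/2}e^{E/50}$ of the sum of its conditional means. Together with \eqref{mean} and Lemma \ref{lem:layer}, this proves \eqref{move} with half the allowed error.

Finally, the defects are now at most $e^{-1.9E}$ by Lemma \ref{lem:geom}. So Lemma \ref{lem:close} makes the program $\frac1{200}$-closed again, with cost and change at most $e^{-1.8E}$.
\end{proof}

\section{Creation of new folds}\label{sec:folds}

We now use moves to build the next admissible program inside the tail. From here on, legs, folds, and the symbols $t_i$, $s_i$, $d_i$, $p^i_\pm$ refer to the new structure. Put
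\[
\Delta=T'-T_*=\frac L{1000S},\qquad \tau_i=T_*+\frac{i\Delta}{11},\qquad\ell=\log^2E .
\]
The $i$-th fold will be an interval of length $O(1/S)$ about $\tau_i$. Throughout we shall have $|A|\le CS$, and the number of moves will be at most $CSE/\eps$.

\subsection{Available moves}\label{sec:moves}
Call $A$ \emph{hyperbolic} if the tail consists of legs on which $A$ is $\bar\kappa$-aligned with $\lambda\ge S/2$, separated by at most ten such folds, each with $d_i\ge E^{-8}$. In this case let $\bar t$ lie in a leg, at distance at least $\Delta/50$ from the next fold, and let $\angle(p(\bar t),e_2)\ge1/10$. Then
\begin{equation}\label{hyp}
|p(t')|\ge E^{-100}e^{S(t'-t)/4}|p(t)|\qquad(\bar t\le t\le t'\le T').
\end{equation}
To see this, expand $p$ in the basis $p_\pm$ of each leg. A vector making an initial angle $d\ge E^{-9}$ with $p_-$ obeys \eqref{hyp} on that leg with the constant $cd$. It leaves the leg within $e^{-cE}$ of $p_+$, and so it enters the next leg with $d\ge E^{-8}/2$. The same holds backward in time, with $e_1$ in place of $e_2$. Since $p\wedge q$ is constant, two vectors obeying \eqref{hyp} satisfy $\angle(p,q)\le CE^{200}e^{-S(t-\bar t)/2}$. The power of $E$ is absent on the first leg.

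Call a pair $(p,q)$ \emph{good} if there are times $\bar t_-\le\bar t_+$ in legs with the following properties:
\begin{itemize}
\item they are at distance at least $\Delta/50$ from $T_*$ and from every fold not between them;
\item $\int_{T_*}^{\bar t_+}|A|\le L/5$;
\item both vectors make an angle at least $1/10$ with $e_1$ at $\bar t_-$, and with $e_2$ at $\bar t_+$.
\end{itemize}
By \eqref{hyp} and its backward form, a hyperbolic program and a good pair satisfy (i) and (ii) of Proposition \ref{prop:amp}. So in case (a) of Proposition \ref{prop:step} we first apply Lemma \ref{lem:close}, with cost and change at most $E^{-3}$. After that, every move with a good pair is available at cost $C\eps E^{-3}$. In case (b) we have $T_*=0$, and the same moves are available at cost $C\eps$, by \eqref{wave} and Lemma \ref{lem:stab}.

All our pairs will satisfy $\int_{T_*}^{T'}\angle(p,q)\le C/S$. On the tail we then have
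\begin{equation}\label{split}
\mathcal P=\gamma_p\big(N(p)-N(q)\big)+(\gamma_p-\gamma_q)N(q),\qquad \gamma_p=1+O(\Delta),\qquad|\gamma_p-\gamma_q|\le C\int_{T_*}^t\angle(p,q)\le\frac CS .
\end{equation}
We call the second term the \emph{residue}. The residues of all moves add up to at most $CE$.

\begin{lemma}\label{lem:keep}
Suppose that fold $i$ has been completed with $d_i\asymp E^{-7}$. Then $d_i\asymp E^{-7}$ throughout all later moves with good pairs for which this fold is not between $\bar t_-$ and $\bar t_+$.
\end{lemma}

\begin{proof}
Let $\bar p=p_+^{i-1}$, normalized at time $s_{i-1}$. Consider one move, and times within $\Delta/100$ of the fold. If the fold precedes $\bar t_-$, then $|\mathcal P|\le e^{-cE}$ there. If it follows $\bar t_+$, then $p$, $q$ and $\bar p$ are parallel up to $e^{-cE}$, and $N(\bar p)\bar p=0$. In both cases $|(\tilde A-A)\bar p|\le2\eps e^{-\sqrt E}|\bar p|$.

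By \eqref{wr}, the direction of $\bar p(s_{i-1})$ changes by at most $C\eps e^{-\sqrt E}$. By Duhamel's formula, $\bar p(t_i+\ell/S)$ changes by at most $\eps e^{-\sqrt E+C\ell}$. The sum of these changes over all moves is less than one.

On the other hand $|\bar p(t_i+\ell/S)|\asymp d_ie^{\Lambda}+e^{-\Lambda}$, where $e^\Lambda\ge e^{\ell/4}$ is the growth of $p_+^i$ on $[t_i,t_i+\ell/S]$. On this interval the program changes by at most $CE$ in total. By \eqref{wr}, $\Lambda$ changes by at most $C\ell^2E/S=o(1)$. Hence $d_i$ changes by a bounded factor.
\end{proof}

\subsection{Creation of one fold}

\begin{lemma}\label{lem:fold}
There are absolute constants $\kappa_*\in(0,\bar\kappa/4)$ and $R\ge1$ with the following property for large $E$. Let $A$ be hyperbolic with completed folds $1,\dots,i-1$, and $\bar\kappa/2$-aligned on its legs. Suppose that it is $\kappa_*$-aligned, with $2S/3\le\lambda\le31S$, for $t\ge\tau_{i-1}+\ell/S$. Then at most $RS/\eps$ moves with good pairs produce a program with
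\begin{equation}\label{pulse}
|\tilde A-A|\le RSe^{-S|t-\tau_i|/2}+R\quad\text{on the tail},\qquad \tfrac12E^{-7}\le\angle\big(p_+^{i-1}(\tau_i),p_-^i(\tau_i)\big)\le E^{-7}.
\end{equation}
Here $p^i_-$ is the material vector equal to $e_2$ at $T'$. The first bound, and the lower bound on the angle, hold at all intermediate stages.
\end{lemma}

Given the lemma, we take the fold to be $|t-\tau_i|\le R'/S$, where $R'$ is a constant so large that \eqref{pulse} leaves the program $\bar\kappa/3$-aligned on both sides. Then all intermediate programs are hyperbolic, and at the end $d_i\asymp E^{-7}$.

\begin{proof}
\textit{Step I: the limiting system.}
Suppose that the statement fails along a sequence with $\kappa_*\to0$, $R\to\infty$ and $E\to\infty$. Use the time $\tau=S(t-\tau_i)$, and let $F_0$ be the fundamental matrix of $A$ equal to $I$ at $\tau=0$. Along a subsequence, $F_0$ converges locally uniformly to $F_\infty=\diag(e^{\Lambda},e^{-\Lambda})$, where $2/3\le\dot\Lambda\le31$. Moreover $|F_0(\tau)\zeta|\ge ce^{|\tau|/4}|\zeta|$, uniformly along the sequence. This holds for $0\le\tau\le\ell$ if $\zeta$ stays away from the line of $e_2$, and for $-\ell\le\tau\le0$ if $\zeta$ stays away from the line of $e_1$.

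Write the fundamental matrix of a modified program as $F=F_0G$, with $G(-\ell)=I$, and extend $G$ by constants outside $[-\ell,\ell]$. For $G\in C([-\infty,\infty];GL_2)$ put
\[
\mathcal V_\zeta(G)(\tau)\,y=G(\tau)\zeta\,(y\wedge\zeta)\int_{-\infty}^\tau\frac{d\tau'}{|F_\infty G\zeta|^2}.
\]
This is a smooth function of $(\zeta,G)$ on the open set where $G(-\infty)\zeta\nparallel e_1$ and $G(+\infty)\zeta\nparallel e_2$. By \eqref{move} and dominated convergence, a move with the pair $(F\zeta,F\zeta')$ changes $G$ by
\[
\frac\eps S\big(\mathcal V_\zeta(G)-\mathcal V_{\zeta'}(G)+o(1)\big),
\]
uniformly near compact subsets of that open set. So repeated moves form a convergent Euler scheme for the flow of $\mathcal V_\zeta-\mathcal V_{\zeta'}$. For $\zeta'$ close to $\zeta$, this flow approximates, after a change of speed, the flow of $\mathcal D=-\partial_\alpha\mathcal V_{\zeta+\alpha n}|_{\alpha=0}$, where $\zeta\wedge n=1$.

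\medskip
\textit{Step II: two explicit flows.}
Let $F=F_\infty G$. Regard vectors as complex numbers, and put $z=x+iy=Fn/F\zeta$, so that $y=|F\zeta|^{-2}$. A change of the basis $(\zeta,n)$ acts on $z$ by a real M\"obius map. The limits $x(\pm\infty)$ give the contracted directions:
\[
n-x(-\infty)\zeta\parallel e_1,\qquad n-x(+\infty)\zeta\parallel G(+\infty)^{-1}e_2 .
\]
Put $Y=\int_{-\infty}^\tau y$. Along $\partial_sG=\mathcal D(G)$ one computes
\[
\partial_s(F\zeta)=-YF\zeta,\qquad\partial_s(Fn)=YFn-2\Big(\int_{-\infty}^\tau xy\Big)F\zeta .
\]
Hence $\partial_s(\dot x,y)=2Y(\dot x,y)$ and $\partial_sY=Y^2$. In terms of the initial curve, the solution is
\begin{equation}\label{liou}
(\dot x_s,y_s)=\frac{(\dot x,y)}{(1-sY)^2},\qquad x_s(-\infty)=x(-\infty),\qquad 0\le s<\frac1{Y(+\infty)} .
\end{equation}
The direction of $G\zeta$ does not change, so the solution stays in the open set of Step I.

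First take $G=I$, $\zeta=(1,-1)/\sqrt2$ and $n=(1,1)/\sqrt2$. Then $x=\tanh2\Lambda$ and $y=\sech2\Lambda$. Run \eqref{liou} up to any allowed $s>0$. The weight $(1-sY)^{-2}$ increases from $1$ to some $\nu>1$. The new curve $z_1$ satisfies $x_1(-\infty)=-1<x_1(+\infty)<2\nu-1$. As $\tau\to+\infty$,
\[
\dot x_1=2\dot\Lambda y^2(\nu+o(1)),\qquad y_1\dot y_1=-2\dot\Lambda y^2(\nu^2+o(1)).
\]
Choose $\xi$ with $x_1(+\infty)-2\nu<\xi<-1$, and pass to the basis in which the curve is $z_2=-1/(z_1-\xi)$. Then $x_2(+\infty)>x_2(-\infty)$. With $X=x_1(+\infty)-\xi\in(0,2\nu)$, we have for large $\tau$
\[
\dot x_2=2\dot\Lambda y^2\nu X^{-3}\big(X-2\nu+o(1)\big)\le-cy^2,\qquad Y_2(+\infty)-Y_2(\tau)\asymp y .
\]
Now run \eqref{liou} in this basis. The difference of the two endpoints is $\int\dot x_2(1-sY_2)^{-2}d\tau$. It is positive at $s=0$, and it tends to $-\infty$ as $s\uparrow1/Y_2(+\infty)$. We stop at a value of $s$ for which it is negative. Along this second flow, $e_1\wedge G(+\infty)^{-1}e_2$ has therefore changed sign.

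\medskip
\textit{Step III: return to the moves.}
Replace the two flows by those of two fixed nearby pairs, and follow them by $O(S/\eps)$ moves. Throughout, $|F\zeta|,|F\zeta'|\ge ce^{|\tau|/4}$ on $[-\ell,\ell]$. At $\tau=\ell$ both vectors are close to the line of $e_1$, and at $\tau=-\ell$ they are close to the line of $e_2$. So the pairs are good with $\bar t_\pm=\tau_i\pm\ell/S$. Their angle is at most $Ce^{-|\tau|/2}$ from the start of leg $i-1$ onward, and at most $e^{-cE}$ before. By \eqref{split}, the first bound in \eqref{pulse} holds with a fixed constant.

The lines of $F^{-1}p_+^{i-1}$ and $F^{-1}p_-^i$ converge to those of $e_1$ and $G(+\infty)^{-1}e_2$. So $p_+^{i-1}\wedge p_-^i$ would change sign if all the moves were carried out. Each move changes the angle in \eqref{pulse} by $O(\eps)$. We stop the first time that this angle is at most $E^{-7}$. Until then the program remains hyperbolic, by Lemma \ref{lem:keep} for the earlier folds. Thus the conclusion holds with a fixed $R$ far along the subsequence, a contradiction.
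\end{proof}

\subsection{Acceleration of the legs}\label{sec:round}
Suppose that $A$ is $\kappa$-aligned on an interval $I$, and let $I'\subset I$ be a subinterval. Put $x_j=e^j|p_+|/|p_-|$. A \emph{round} on $I'$ consists of one move with the pair $e^jp_+\pm p_-$ for each integer $j$ such that $|\log x_j|\le1/2$ somewhere on $I'$. There are at most $2+3\int_{I'}\lambda$ such integers.

Within a round we keep the values of the pairs at $T_*$ fixed. The program changes by at most $CE\eps$ during the round, so by Lemma \ref{lem:stab} the directions change by at most $e^{-E}$, which is negligible. By Lemma \ref{lem:pair} and \eqref{split}, apart from residues and the errors in \eqref{move}, a round adds a matrix that is $\kappa$-aligned on $I$. Its first diagonal entry $\eps g$ satisfies
\begin{equation}\label{g}
g\ge\tfrac34\ \text{ on }I',\qquad g(t)\le\min\big(5,\,Ce^{-\operatorname{dist}(t,I')\min_I\lambda}\big)\ \text{ on }I .
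\end{equation}
Since $\kappa$-aligned matrices form a convex cone, only residues and errors can increase $\kappa$.

\subsection{Completion of the proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
(a) After the initial closing, apply Lemma \ref{lem:fold} for $i=1,\dots,10$ in this order. We obtain eleven legs, the first of which starts at $T_*$. By \eqref{pulse}, on the part $I$ of each leg at distance at least $\ell/S$ from $\tau_1,\dots,\tau_{10}$, the program is $(\kappa+C/S)$-aligned.

Let $E'=KE$ and $S'=K^{5/4}S$. The middle half of each leg has length at least $\Delta/23\ge400E'/S'$. Fill it with consecutive \emph{slots} of length $L/(1000S')$. To \emph{process} a slot means to perform $\lceil2S'/\eps\rceil$ rounds on it. We process slots from later to earlier times, as follows.
\begin{itemize}
\item In leg $10$, we process consecutive slots of total length between $2E'/S'$ and $3E'/S'$.
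\item In the legs $9,8,\dots,0$, we process slots until $\int\lambda$ over the leg first exceeds $2E'$.
\end{itemize}
By \eqref{g}, we have $\frac54S'\le\lambda\le21S'$ on processed slots, and $S/2\le\lambda\le21S'$ on all legs. Each slot adds at most $L/40$ to $\int\lambda$. The number of slots used is bounded, so the number of moves is at most $CSE/\eps$.

We check that these moves are available. When a slot is processed, no earlier slot has been processed. Hence the integral of $|A|$ from $T_*$ to the end of the slot is at most $L/10$. So each pair is good, with $\bar t_-=\bar t_+$ a time in the slot at which $|\log x_j|\le1/2$. The terms $N(p)-N(q)$ are exponentially small outside the interval $I$ of the current leg. Residues and errors add up to $CE$, so they increase the alignment parameters by at most $CE/S=CE^{-1/4}$. By Lemma \ref{lem:keep}, $d_i\asymp E^{-7}$ throughout. Thus the program stays hyperbolic.

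Finally, let $\tilde T_*$ be the time at which $\int_{t_{10}}^t\lambda=E'$, and put $\tilde T'=\tilde T_*+KL/(1000S')$. Both times lie in the processed part of leg $10$, which gives (A4) at level $E'$. Ending leg $10$ at $\tilde T_*$ changes $d_{10}$ by an exponentially small amount. Conditions (A2) and (A3) hold with room to spare, once $C_1$ is fixed large enough in terms of $K$, $R$ and $R'$. Condition (A1) holds because $\int_0^{T_*}|A|\le30E$. The total cost is at most
\[
E^{-3}+\frac{CSE}{\eps}\cdot C\eps E^{-3}\le CE^{-3/4}\le E^{-1/2},
\]
and the total change on $[0,T_*]$ is at most $E^{-3}+CSEe^{-\sqrt E}\le E^{-2}$.

(b) It suffices to reach a program satisfying (A4) with $T_*=0$ and $\kappa\le\kappa_*/8$. The construction in (a) then applies, with moves of cost $C\eps$.

Fix a small $\delta>0$. By \eqref{wave}, add two shears with initial directions $(1,\pm1)$ and initial amplitudes $\pm\delta/T'$. For large $E$ the result is $\frac\delta{T'}(\diag(1,-1)+O(\delta))$. It is $\kappa_*/16$-aligned if $\delta$ is small enough.

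Now perform rounds with $I'=I=[0,T']$ until $\min\lambda\ge S$. By \eqref{g}, $\max\lambda\le10\min\lambda$ throughout. In particular $\int|A|\le L/10$, so the moves are available by \eqref{wave} and Lemma \ref{lem:stab}. A round has at most $C_\delta T'\min\lambda$ pairs, each with residue at most $C\eps/\min\lambda$. So it increases $\kappa$ by at most $C_\delta T'\eps/\min\lambda$, while it increases $\min\lambda$ by at least $\eps/2$. The total increase of $\kappa$ is at most $C_\delta T'\log E$, which tends to zero. This finishes the proof.
\end{proof}

\section{Conclusion}

Laplacian magnetic diffusion does not prevent finite time blow-up of classical, finite energy solutions of the inviscid MHD equations in the plane. In particular, Vishik's global theorem for the 2D Euler equations does not extend to \eqref{MHD} in $B^1_{\infty,1}$. The argument uses the scale invariance of this class in an essential way, since Lemma \ref{lem:glue} places the layers at uncontrolled, widely separated scales. A blow-up from H\"older continuous or smooth vorticity would require a quantitative relation between the amplitude of a layer and its scale, which we do not have.

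\appendix
\section{Construction and insertion of layers}

\begin{proof}[Proof of Lemma \ref{lem:shadow}]
Assume first that there are no shears. In material variables, \eqref{layer} is the Euler equation for a time-dependent flat metric with a bounded linear term. So it is locally well-posed in $H^4$, with persistence of higher regularity. Let $V$ be the solution with datum $\bar V(0)$, let $Z=V-\bar V$, and let $\mathcal E$ be the error. For $0\le k\le4$, in the physical variable,
\[
\frac d{dt}\|\nabla^kZ\|_{L^2}\le C\big(1+|A|+\|\nabla\bar V\|_{L^\infty}\big)\|\nabla^kZ\|_{L^2}+Ce^\Gamma\sum_{j<k}\|\nabla^jZ\|_{L^2}+C\|Z\|_{H^4}^2+\|\mathcal E\|_{H^4}.
\]
Gronwall's inequality for $k=0,\dots,4$ in turn, and a continuity argument, give $\|Z\|_{H^4}\le e^{C\Gamma}\delta$ on $[0,T']$. The assertions follow.

In the general case we truncate each shear in two steps. First we subtract from $\eta$ the function $M^{-1}\chi_1(z/M)\int\eta$, where $\chi_1\in C_c^\infty$ has integral one. The result is again an exact shear, and the interaction terms change by $O(M^{-1/2})$ in $H^4$. Now the stream function and the pressure of the shear have compact support in $z=p\wedge x$. We multiply both by $\chi_0(z'/M')$, where $z'$ is a complementary material coordinate, and call the new stream function $\psi$.

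Let $M'\to\infty$. The new local errors are $O(1/M')$ on a set of area $O(M')$, and the interaction terms converge in $H^4$. By Plancherel's theorem, the error from $\cR-r(t,p)$ is at most $C\|\partial_{z'}\psi\|_{H^4}$, which tends to zero. Here the constants may depend on everything except $M'$. The truncated vorticity is $-\gamma\eta'(z)\chi_0(z'/M')+o(1)$ in $\W$. Thus the first case applies for $M'\gg M\gg1$.

For the last assertion, let $F$ and $\tilde F$ be the fundamental matrices of two nearby programs, both equal to $I$ at $t=0$, and put $\Phi=\tilde FF^{-1}$. Then $\Phi V(t,\Phi^{-1}x)$ solves the new equation up to a small error in $H^4$, and the first case applies again.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:glue}]
By induction and the last assertion of Lemma \ref{lem:shadow}, it suffices to insert one layer $V$ over the trace $(A,\beta)$. For small $\rho>0$ we write
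\[
\tilde u=u+\rho\,u'(t,y),\qquad\tilde b=b+\rho\,b'(t,y),\qquad y=\frac{x-X(t)}\rho,
\]
with $u'(0)=V(0)$ and $b'(0)=0$. Put $u_\rho=\rho^{-1}(u(t,X+\rho y)-u(t,X))$ and $b_\rho=\rho^{-1}b(t,X+\rho y)$. All their derivatives of positive order in $y$ are bounded uniformly in $\rho\le1$. The equations become
\begin{align*}
\partial_tu'+(u_\rho+u')\cdot\nabla u'+u'\cdot\nabla u_\rho+\nabla P'&=(b_\rho+b')\cdot\nabla b'+b'\cdot\nabla b_\rho,\\
\partial_tb'+(u_\rho+u')\cdot\nabla b'+u'\cdot\nabla b_\rho&=(b_\rho+b')\cdot\nabla u'+b'\cdot\nabla u_\rho+\rho^{-2}\Delta b' .
\end{align*}

In material variables $V\in C^1_tH^6$. We approximate it in that space by a divergence-free field $V_1$ whose Fourier transform is smooth and supported in a fixed annulus. Given $\delta_1>0$, we may arrange that $V_1$ is within $\delta_1$ of $V$ in $C_tH^6$ and solves \eqref{layer} up to $\delta_1$ in $C_tH^4$.

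We use the approximate solution $(V_1,-\rho\Delta^{-1}\beta\cdot\nabla V_1)$. By Taylor's formula, its error in the first equation is $\delta_1+O(\rho)$ in $H^4$. In the second equation the terms of order $\rho^{-1}$ cancel. The error there is $f+O(\rho)$, where
\[
f=V_1\cdot\nabla b(t,X)-\big(y\cdot\nabla b(t,X)\big)\cdot\nabla V_1 .
\]
Since $\hat f$ vanishes near the origin, $|\langle f,g\rangle_{H^4}|\le\frac12\rho^{-2}\|\nabla g\|_{H^4}^2+O(\rho^2)$ for all $g$. The constants in these $O$ terms may depend on $V_1$.

We estimate the difference between the exact and the approximate solution in $H^4$. The two terms containing $b_\rho\cdot\nabla$ cancel at top order, and their commutators involve only derivatives of $b_\rho$. So the Gronwall constant does not depend on $\delta_1$ or on small $\rho$. Letting $\rho\to0$ and then $\delta_1\to0$, we find that the solution exists on $[0,T']$ for small $\rho$, stays in $H^\infty$, and satisfies
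\[
(u',b')\to(V,0)\qquad\text{in }C([0,T'];H^4).
\]

The new trajectory is $X+\rho Y_\rho$, where $\dot Y_\rho=(u_\rho+u')(t,Y_\rho)$. Hence $Y_\rho\to Y$, and the new trace converges uniformly to $(A+\cO,\beta)$. The stated bounds follow from the scale invariance of $\W$ and from $\|\rho g(\cdot/\rho)\|_{H^1}\le\rho\|g\|_{H^1}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag} L. Ag\'elas, \textit{Global regularity for logarithmically critical 2D MHD equations with zero viscosity}, Monatsh. Math. \textbf{181} (2016), 245--266.

\bibitem{Ang} \textit{Angular concentration at vorticity maxima in two-dimensional resistive MHD}, preprint, arXiv:2612.42614.

\bibitem{BL} J. Bourgain and D. Li, \textit{Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces}, Invent. Math. \textbf{201} (2015), 97--157.

\bibitem{CW} C. Cao and J. Wu, \textit{Global regularity for the 2D MHD equations with mixed partial dissipation and magnetic diffusion}, Adv. Math. \textbf{226} (2011), 1803--1822.

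\bibitem{CWY} C. Cao, J. Wu and B. Yuan, \textit{The 2D incompressible magnetohydrodynamics equations with only magnetic diffusion}, SIAM J. Math. Anal. \textbf{46} (2014), 588--602.

\bibitem{CM} D. C\'ordoba and L. Mart\'inez-Zoroa, \textit{Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,\frac12-\epsilon}\cap L^2$ force}, arXiv:2309.08495.

\bibitem{CC} A. D. D. Craik and W. O. Criminale, \textit{Evolution of wavelike disturbances in shear flows: a class of exact solutions of the Navier--Stokes equations}, Proc. Roy. Soc. London Ser. A \textbf{406} (1986), 13--26.

\bibitem{EM} T. M. Elgindi and N. Masmoudi, \textit{$L^\infty$ ill-posedness for a class of equations arising in hydrodynamics}, Arch. Ration. Mech. Anal. \textbf{235} (2020), 1979--2025.

\bibitem{EK} T. M. Elgindi and K. R. Shikh Khalil, \textit{Strong ill-posedness in $L^\infty$ for the Riesz transform problem}, arXiv:2207.04556.

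\bibitem{GTS} S. Gonchenko, D. Turaev and L. Shilnikov, \textit{Homoclinic tangencies of arbitrarily high orders in conservative and dissipative two-dimensional maps}, Nonlinearity \textbf{20} (2007), 241--275.

\bibitem{HK} T. Hmidi and S. Keraani, \textit{Incompressible viscous flows in borderline Besov spaces}, Arch. Ration. Mech. Anal. \textbf{189} (2008), 283--300.

\bibitem{JY} I.-J. Jeong and T. Yoneda, \textit{A remark on the zeroth law and instantaneous vortex stretching on the incompressible 3D Euler equations}, arXiv preprint (2019).

\bibitem{JNWXY} Q. Jiu, D. Niu, J. Wu, X. Xu and H. Yu, \textit{The 2D magnetohydrodynamic equations with magnetic diffusion}, Nonlinearity \textbf{28} (2015), 3935--3955.

\bibitem{JZ} Q. Jiu and J. Zhao, \textit{Global regularity of 2D generalized MHD equations with magnetic diffusion}, Z. Angew. Math. Phys. \textbf{66} (2015), 677--687.

\bibitem{KS} A. Kiselev and V. \v{S}ver\'ak, \textit{Small scale creation for solutions of the incompressible two-dimensional Euler equation}, Ann. of Math. \textbf{180} (2014), 1205--1220.

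\bibitem{LZ} Z. Lei and Y. Zhou, \textit{BKM's criterion and global weak solutions for magnetohydrodynamics with zero viscosity}, Discrete Contin. Dyn. Syst. \textbf{25} (2009), 575--583.

\bibitem{V} M. Vishik, \textit{Hydrodynamics in Besov spaces}, Arch. Ration. Mech. Anal. \textbf{145} (1998), 197--214.

\bibitem{WZ} D. Wei and Z. Zhang, \textit{Global well-posedness for the 2-D MHD equations with magnetic diffusion}, Commun. Math. Res. \textbf{36} (2020), 377--389.

\bibitem{WuZ} J. Wu and J. Zhao, \textit{Mild ill-posedness in $L^\infty$ for 2D resistive MHD equations near a background magnetic field}, Int. Math. Res. Not. (2023).

\bibitem{YY} W. Ye and Z. Yin, \textit{Global well-posedness for the non-viscous MHD equations with magnetic diffusion in critical Besov spaces}, Acta Math. Sin. (Engl. Ser.) \textbf{38} (2022).

\bibitem{YZ} B. Yuan and J. Zhao, \textit{Global regularity of 2D almost resistive MHD equations}, Nonlinear Anal. Real World Appl. \textbf{41} (2018), 53--65.

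\bibitem{ZZ} Y. Zhou and Y. Zhu, \textit{Global classical solutions of 2D MHD system with only magnetic diffusion on periodic domain}, J. Math. Phys. \textbf{59} (2018), 081505.

\end{thebibliography}

\end{document}
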